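\documentclass{amsart}
\usepackage{amssymb}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\G}{\mathcal{G}}
\newcommand{\FM}{F^{\e}_M}
\newcommand{\FN}{F^{\e}_N}
\newcommand{\norm}[1]{\Vert#1\Vert}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Convergence rates for nearly monotone schemes]
{Convergence rates of nearly monotone schemes for degenerate nonconvex elliptic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Froese and Oberman proved that stable, consistent, nearly monotone schemes converge to the viscosity solution of a degenerate elliptic equation. Their theorem gives no rate. Even for monotone schemes, rates for second order equations have required the equation to be convex, uniformly elliptic, or of a special form. We prove an algebraic rate without these restrictions. In dimension $d$ the exponent is at least $c/\log(d+1)$. This order is optimal: for a Lipschitz equation discretized by centered differences, the exponent can be as small as $C/\log d$. The main tool is a version of the Crandall--Ishii theorem on sums in which the test functions touch on balls of polynomial size. The estimate applies to degenerate Isaacs equations and to filtered schemes for the Monge--Amp\`ere equation.
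\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Monotone schemes are the standard way to compute viscosity solutions, because their convergence follows from little more than a comparison principle. It is natural to ask how fast they converge in the same generality.

We consider a degenerate elliptic equation in an open set $\Omega\subset\R^d$,
\begin{equation}\label{PDE}\tag{PDE}
F[u](x)=F(x,u(x),\nabla u(x),D^2u(x))=0,\quad x\in\Omega,
\end{equation}
with the boundary condition
\begin{equation}\label{D}\tag{D}
u(x)=g(x),\quad x\in\partial\Omega.
\end{equation}
The case $\Omega=\R^d$ is allowed. Examples include the Monge--Amp\`ere equation and the Isaacs equations of stochastic differential games. The latter are neither convex nor concave in $D^2u$.

Barles and Souganidis~\cite{BS} proved the convergence of stable, consistent, monotone schemes. Froese and Oberman~\cite[Theorem~1]{FO} extended this to \emph{nearly monotone} schemes, which differ from a monotone scheme by at most $m(\e)\to0$, where $\e$ is the discretization parameter. This class contains their filtered schemes. Both proofs are by compactness and give no bound on the error.

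\subsection{Contribution of this work}
We turn the theorem of Froese and Oberman into an error estimate. Theorem~\ref{thm:rate} states that the discrete solutions satisfy
\begin{equation}\label{intro}
\sup|u^\e-u|\le C\bigl(\e^{\kappa}+m(\e)^{1/\ell}\bigr),
\qquad \kappa=\frac{c}{\log(d+1)}.
\end{equation}
Here $\ell=1$ for Isaacs equations and $\ell=d$ for the Monge--Amp\`ere equation. The hypotheses are the usual sufficient conditions for comparison and convergence, with each modulus of continuity taken to be a power. We assume neither convexity nor uniform ellipticity, and $u$ need only be H\"older continuous. The constant $c$ depends only on the exponents in the hypotheses. To our knowledge this is the first rate for general degenerate nonconvex second order equations, even when $m(\e)=0$.

For convex equations the known exponents do not depend on the dimension, and one might hope for the same here. Theorem~\ref{thm:sharp} shows that this is false: the order $1/\log d$ in~\eqref{intro} cannot be improved, even for centered differences on a Cartesian grid. We do not determine the best exponent in any fixed dimension, and the constants in the two bounds are far apart.

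\subsection{The heuristics of the estimate}
Comparison proofs rest on the theorem on sums~\cite[Theorem~3.2]{CIL}. When a subsolution $u$ touches a supersolution $v$ from below, it provides a paraboloid touching $u$ from above and another touching $v$ from below, with almost ordered Hessians. It does not say how large the neighborhoods of contact are. A scheme, however, can only use a test function that stays on one side of the solution over a whole stencil. We show that the Hessians can be ordered up to an error $\sigma$ with contact on balls of radius $\sigma^{C\log(d+1)}$.

Here is the idea. After the usual regularization, $u$ is convex. The graph of $\nabla u$ has dimension $d$ in $\R^{2d}$, so its $r$-neighborhood has volume $O(r^d)$. Hence there is a Lipschitz convex function $\Phi(x,p)$ whose Hessian determinant is at least of order $r^{-d}$ near the graph. We evolve $u$ by $u_t=\Phi(x,\nabla u)$ for a short time, updating $\Phi$ as the graph moves. This changes $u$ very little. It raises $D^2u$ along characteristics, at a rate given by the part of $D^2\Phi$ tangent to the graph. Where the evolved function touches $v$, the Hessian cannot have risen much, so the large determinant must come from the transverse part. This forces $u$ and $v$ to be almost quadratic in more than half of the directions. We eliminate those directions and repeat, about $\log_2d$ times.

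\subsection{Error estimates for monotone schemes}
Rates for first order equations go back to Crandall and Lions~\cite{CL} and Souganidis~\cite{Sou}. For convex or concave second order equations they are due to Krylov~\cite{K97,K00,K05} and to Barles and Jakobsen~\cite{BJ}. These proofs allow degeneracy, but they use convexity to mollify subsolutions.

Caffarelli and Souganidis~\cite{CS} obtained an algebraic rate for nonconvex uniformly elliptic equations, and theirs is the closest earlier work. It was extended by Turanova~\cite{Tur} and by Krylov~\cite{K14,K15}, in some cases to rougher $x$-dependence than we allow. These results rely on regularity theory. Their exponents are not explicit and may depend on the ellipticity constants; see the introduction of~\cite{K15}. For degenerate nonconvex equations, rates were known in special cases, such as one space dimension~\cite{J04}, obstacle problems for convex operators~\cite{BMZ,J06}, and nonlocal equations of order less than two~\cite{BCJ}.

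The idea of touching by paraboloids on balls of a fixed radius comes from~\cite{CS}. The use of a convex function with large Hessian determinant on a small set comes from the estimates of Aleksandrov and Krylov for linear equations; see~\cite[Chapter~2]{K80}.

\subsection{Nonmonotone schemes}
Filtered schemes have been analyzed for Bellman equations in~\cite{BPR}, and for a two-scale discretization of the Monge--Amp\`ere equation in~\cite{NN}. Rates for the underlying two-scale method, for solutions with bounded Hessian, are proved in~\cite{NNZ}. Basti and Camilli~\cite{BC} recently gave a convergence criterion that covers some schemes which are not nearly monotone. Their criterion is qualitative.

\section{Approximation of Degenerate Elliptic Equations}

\subsection{Assumptions on the equation}
We use viscosity solutions as defined in~\cite{CIL}. For a symmetric matrix, $|X|$ is the operator norm. Norms $\norm{\cdot}_{C^k}$ are taken over $\R^d$. Fix $\gamma\in(0,1]$, an integer $k\ge2$, $\ell\in[1,k]$, and $L\ge1$.

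\begin{definition}[Admissible]
The operator $F$ is \emph{admissible} if the following conditions hold for all $R\ge1$ and $x,y\in\Omega$.
\begin{itemize}
\item[(F1)] $F(x,r,p,X)$ is nondecreasing in $r$ and nonincreasing in $X$. Whenever $|r|$, $|p|$, $|q|$, $|X|$, $|Y|$ are at most $R$,
\[
|F(x,r,p,X)-F(x,r,q,Y)|\le LR^k(|p-q|+|X-Y|)^\gamma.
\]
\item[(F2)] If $\alpha\ge1$, $|r|\le R$, $\alpha|x-y|^2+|x-y|\le1$, and
\begin{equation}\label{matrix}
-3\alpha\begin{pmatrix}I&0\\0&I\end{pmatrix}\le
\begin{pmatrix}X&0\\0&-Y\end{pmatrix}\le
3\alpha\begin{pmatrix}I&-I\\-I&I\end{pmatrix},
\end{equation}
then, with $p=\alpha(x-y)$,
\[
F(y,r,p,Y)-F(x,r,p,X)\le LR^k(\alpha|x-y|^2+|x-y|)^\gamma.
\]
\item[(F3)] There is a fixed function $\psi\ge0$ with $\norm{\psi}_{C^k}\le L$ such that, for $0\le t\le1$,
\[
F(x,r+t\psi(x),p+t\nabla\psi(x),X+tD^2\psi(x))\ge F(x,r,p,X)+t^\ell/L.
\]
\end{itemize}
\end{definition}

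Condition (F2) is the structure condition~\cite[(3.14)]{CIL} with a H\"older modulus. Condition (F3) holds with $\psi=1$ and $\ell=1$ when $\partial_rF\ge1/L$.

\begin{definition}[Barriers]
The problem \eqref{PDE}, \eqref{D} \emph{has barriers} if for all $x_0\in\partial\Omega$ and $s\in(0,1)$ there are functions $\phi^\pm$ with $\norm{\phi^\pm}_{C^k}\le Ls^{-k}$ such that
\[
F[\phi^-]\le0\le F[\phi^+]\text{ in }\Omega,\qquad
\phi^-\le g\le\phi^+\text{ on }\partial\Omega,\qquad
(\phi^+-\phi^-)(x_0)\le s.
\]
\end{definition}

\subsection{Approximation schemes}
Let $0<\e<1$ and let $\G=\G^\e\subset\overline\Omega$ be a closed set, for instance a grid or all of $\overline\Omega$. A scheme assigns a number $F^\e[w](x)=F^\e(x,w(x),w(\cdot))$ to each $x\in\G\cap\Omega$ and each bounded function $w$ on $\G$.

\begin{definition}[Nearly monotone~\cite{FO}]
A scheme $\FM$ is \emph{monotone} if $w\ge w'$ implies $\FM(x,s,w)\le\FM(x,s,w')$. A scheme is \emph{nearly monotone} if $F^\e=\FM+\FN$, where $\FM$ is monotone and $|\FN[w](x)|\le m(\e)$ for all $w$ and $x$.
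\end{definition}

\begin{definition}[Consistent]
A nearly monotone scheme is \emph{consistent} if
\[
|\FM[\phi](x)-F[\phi](x)|\le L\e^\gamma(1+\norm{\phi}_{C^k})^k
\]
for all $x\in\G\cap\Omega$ and all $\phi$ with $\norm\phi_{C^k}<\infty$.
\end{definition}

\begin{definition}[Stable solution]
A \emph{stable solution} is a continuous function $u^\e$ on $\G$ with $|u^\e|\le L$ and $F^\e[u^\e]=0$ on $\G\cap\Omega$.
\end{definition}

On a discrete grid, continuity is automatic. Stable solutions need not be unique.

\begin{definition}[Touching at scale $h$]
A function $\phi$ \emph{touches $w$ from above at $x$ at scale $h$} if $\phi(x)=w(x)$ and $\phi\ge w$ at all points of $B_h(x)$ where $w$ is defined. Touching from below is defined by reversing the inequality.
\end{definition}

\subsection{Proof of the error estimate}
Throughout the article we write
\[
\beta=\beta(d)=6\lfloor\log_2(d+1)\rfloor .
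\]

\begin{theorem}[Rate of Convergence]\label{thm:rate}
Let $F$ be admissible. Let $u$ be a viscosity solution of~\eqref{PDE} with $|u|\le L$ and $|u(x)-u(y)|\le L|x-y|^\gamma$ on $\overline\Omega$. Let $u^\e$ be any stable solution of a consistent, nearly monotone scheme. Then
\begin{equation}\label{rate}
\sup_\G|u^\e-u|\le C\bigl(\e^\kappa+m(\e)^{1/\ell}\bigr)
+\sup_{\substack{x\in\G\\ \dist(x,\partial\Omega)\le\e^\kappa}}|u^\e-u|,
\qquad\kappa=\frac{c(\gamma,k)}{\log(d+1)},
\end{equation}
where $c(\gamma,k)>0$ and $C=C(d,\gamma,k,L)$. The last supremum can be omitted if $\Omega=\R^d$. It can also be omitted if the problem has barriers, $u=g$ on $\partial\Omega$, and $u^\e=g$ on $\G\cap\partial\Omega$.
\end{theorem}

The proof uses the elementary Lemma~\ref{lem:touch} below and the following theorem, which is proved in \S\ref{sec:sums}.

\begin{theorem}[Theorem on Sums at a Finite Scale]\label{thm:sums}
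Let $U$ and $-W$ be upper semicontinuous functions from $\R^d$ to $[-\infty,\infty)$ which are bounded above, and let $\alpha>0$. Suppose that $U(x)-W(y)-\frac\alpha2|x-y|^2$ attains a finite maximum $S$ at $(\hat x,\hat y)$. Then for each $\sigma\in(0,1)$ there are $x,y,p,q\in\R^d$ and matrices $X,Y$ satisfying~\eqref{matrix} such that
\begin{gather*}
|x-\hat x|+|y-\hat y|\le C\sigma,\qquad
|p-\alpha(x-y)|+|q-\alpha(x-y)|\le C\alpha\sigma,\\
U(x)-W(y)\ge S-C\alpha\sigma^2,
\end{gather*}
and, for all $|z|\le c\sigma^{\beta+1}$,
\begin{align*}
U(x+z)&\le U(x)+p\cdot z+\tfrac12Xz\cdot z+C\alpha\sigma|z|^2,\\
W(y+z)&\ge W(y)+q\cdot z+\tfrac12Yz\cdot z-C\alpha\sigma|z|^2.
\end{align*}
The constants $c,C>0$ depend only on $d$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Since $|u^\e-u|\le2L$, we may assume that $\e$ and $m=m(\e)$ are small. Set
\[
\theta=\frac{\gamma^2}{2k^2(k+2)(\beta+1)},\quad
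\kappa=\frac{\theta\gamma^2}{2k},\quad
\alpha=\e^{-\theta},\quad
\sigma=\alpha^{-(k+2)/\gamma},\quad
h=c\sigma^{\beta+1},
\]
with $c$ from Theorem~\ref{thm:sums}. These choices give
\begin{equation}\label{choices}
\e^\gamma h^{-k^2}\le C/\alpha,\qquad \alpha^k(\alpha\sigma)^\gamma\le1/\alpha.
\end{equation}
Note that~\eqref{rate} remains true if $\kappa$ is decreased.

\emph{Doubling the variables.}
Let $(w_1,w_2)$ be either $(u^\e,u)$ or $(u,u^\e)$. Extend $w_1$ by $-\infty$ and $w_2$ by $+\infty$ to all of $\R^d$. Let $\langle x\rangle=(1+|x|^2)^{1/2}$, let $0<\mu\le\sigma$, and put
\[
t=\bigl(2Lm+C_0\alpha^{-\gamma^2/2}\bigr)^{1/\ell}\le1,\qquad
\varphi=t\psi+\mu\langle\cdot\rangle,\qquad U=w_1-\varphi,\qquad W=w_2,
\]
where $C_0$ is chosen below. The function $U(x)-W(y)-\frac\alpha2|x-y|^2$ attains its maximum $S$ at some $(\hat x,\hat y)$. Let $b$ be the last supremum in~\eqref{rate}, with $b=0$ if the set is empty. We claim that
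\begin{equation}\label{claim}
S\le b+C_1\alpha^{-\gamma/2}
\end{equation}
for a large constant $C_1$. Letting $\mu\to0$ then gives $w_1-w_2\le b+C_1\alpha^{-\gamma/2}+Lt$ on $\G$, which proves~\eqref{rate}.

Suppose that~\eqref{claim} fails. Then $S>0$, so $|\hat x-\hat y|\le C\alpha^{-1/2}$. Let $\hat z\in\{\hat x,\hat y\}$ be the point at which $u^\e$ is evaluated. Comparing with $(\hat z,\hat z)$ and using the H\"older continuity of $u$, we find
\[
\alpha|\hat x-\hat y|^2\le C\alpha^{-\gamma/2},\qquad
S\le|u^\e-u|(\hat z)+C\alpha^{-\gamma/2}.
\]
For large $C_1$ the second inequality forces $\dist(\hat z,\partial\Omega)>\e^\kappa$.

Apply Theorem~\ref{thm:sums}. Since $\kappa\le\theta/4$, the points $x,y$ lie in $\Omega$. They satisfy $\alpha|x-y|^2+|x-y|\le C\alpha^{-\gamma/2}$ and $U(x)\ge W(y)$. Thus $w_1(x)\ge r+t\psi(x)$, where $r=w_2(y)$. Lemma~\ref{lem:touch} and~\eqref{choices} give
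\begin{align*}
F\bigl(x,w_1(x),p+\nabla\varphi(x),X+C\alpha\sigma I+D^2\varphi(x)\bigr)&\le m+C/\alpha,\\
F(y,r,q,Y-C\alpha\sigma I)&\ge-m-C/\alpha.
\end{align*}
We use (F1) with $R=C\alpha$, then~\eqref{choices} and (F3), to obtain
\begin{align*}
F(x,r,\alpha(x-y),X)+t^\ell/L&\le m+C/\alpha,\\
F(y,r,\alpha(x-y),Y)&\ge-m-C/\alpha.
\end{align*}
Subtracting and using (F2) yields $t^\ell\le2Lm+C\alpha^{-\gamma^2/2}$, with $C$ independent of $C_0$. For $C_0>C$ this is a contradiction.

\emph{The boundary term.}
Suppose that there are barriers and that the boundary conditions hold. Take $\phi^\pm$ for a point $x_0\in\partial\Omega$ and $s=\e^{\kappa/(k+1)}$. Let $w$ be $u$ or $u^\e$, and let $t\in(0,1]$. If $w-\phi^+-t\psi$ is positive somewhere, then for small $\mu$ the function $w-\phi^+-t\psi-\mu\langle\cdot\rangle$ has a positive maximum at a point of $\Omega$. Apply Lemma~\ref{lem:touch} there at scale $cs^k$, use (F1) and (F3), and let $\mu\to0$. The result is
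\[
t^\ell/L\le m+C\e^\gamma s^{-k^3}\le m+C\e^{\gamma/2}.
\]
This fails for $t=C(m^{1/\ell}+\e^\kappa)$ with $C$ large. For that $t$ we therefore have $w\le\phi^++Lt$, and in the same way $w\ge\phi^--Lt$. Within distance $\e^\kappa$ of $x_0$ it follows that
\[
|u^\e-u|\le s+Cs^{-k}\e^\kappa+2Lt\le C(s+m^{1/\ell}).
\]
Replacing $\kappa$ by $\kappa/(k+1)$ completes the proof.
\end{proof}

\begin{lemma}[Test Functions]\label{lem:touch}
In the setting of Theorem~\ref{thm:rate}, let $w$ be $u$ or $u^\e$. Suppose that $\phi$ touches $w$ from above at $x\in\Omega$ at scale $h\le1$, and that its derivatives of orders $1,\dots,k$ are bounded by $1/h$ on $B_h(x)$. Then
\[
F[\phi](x)\le m(\e)+C\e^\gamma h^{-k^2}.
\]
For touching from below, the same bound holds for $-F[\phi](x)$.
\end{lemma}

\begin{proof}
For $w=u$ this follows from the definition of a viscosity solution. For $w=u^\e$, take a standard cutoff $\chi$ supported in $B_h(x)$ and equal to $1$ near $x$. Then $\tilde\phi=\chi\phi+(1-\chi)L$ satisfies $\tilde\phi\ge u^\e$ on $\G$ and $\norm{\tilde\phi}_{C^k}\le Ch^{-k}$. Monotonicity gives $\FM[\tilde\phi](x)\le\FM[u^\e](x)\le m(\e)$, and consistency gives the result. The other case is symmetric.
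\end{proof}

\section{The Theorem on Sums at a Finite Scale}\label{sec:sums}

In this section all constants depend only on $d$. A function $u$ is \emph{$K$-semiconvex} if $u+\frac K2|x|^2$ is convex. For a convex function, $\partial u$ is the subdifferential and $u^*$ is the Legendre transform.

\begin{definition}[Contact pair]
Functions $u,v:\R^d\to\R$ form a \emph{contact pair} if $u$ and $-v$ are $1$-semiconvex, $u\le v$ on $B_5$, and $u(0)=v(0)$.
\end{definition}

The functions of a contact pair are differentiable at $0$ and have the same tangent plane there. On $B_5$, both lie within $\frac12|x|^2$ of that plane.

\subsection{Reduction to contact pairs}
We deduce Theorem~\ref{thm:sums} from Lemma~\ref{lem:pair} below by the convolution argument of~\cite[Appendix]{CIL}.

\begin{proof}[Proof of Theorem~\ref{thm:sums}]
After dividing by $2\alpha$ and translating, we may assume that $\alpha=\frac12$ and $\hat y=-\hat x$. The functions
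\[
u(\xi)=\max_x\{U(x)-\tfrac12|x-\xi|^2\},\qquad
v(\eta)=S+\min_y\{W(y)+\tfrac12|y-\eta|^2\}
\]
form a contact pair with gradient $\hat x$ at $0$. Apply Lemma~\ref{lem:pair} to $\sigma^{-2}u(\sigma\,\cdot)$ and $\sigma^{-2}v(\sigma\,\cdot)$. We obtain quadratic polynomials touching $u$ from above at $\xi$ and $v$ from below at $\eta$, at scale $c\sigma^{\beta+1}$, with $|\xi|,|\eta|\le\sigma$. Let $p,q$ be their gradients at these points and $X_0,Y_0$ their Hessians. By the lemma and semiconvexity,
\[
-I\le X_0\le Y_0+\sigma I,\qquad Y_0\le I.
\]

Let $x$ and $y$ attain the extrema defining $u(\xi)$ and $v(\eta)$. Then $p=x-\xi$ and $q=\eta-y$. On $B_{2\sigma}$, both $u$ and $v$ are within $2\sigma^2$ of their tangent plane at $0$. Semiconvexity then gives $|p-\hat x|+|q-\hat x|\le C\sigma$, which implies the stated bounds on $x,y,p,q$. Moreover,
\begin{align*}
U(x)-W(y)&\ge S+u(\xi)-v(\eta)+\tfrac12|p|^2\\
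&\ge S-2\sigma|\hat x|-\sigma^2+\tfrac12|p|^2\ge S-C\sigma^2.
\end{align*}

Put $Z=Y_0/(1+\sigma)$, so that $|Z|\le1$, $X_0\le Z+2\sigma I$ and $Y_0\ge Z-\sigma I$. Define $X=Z(I+Z/3)^{-1}$ and $Y=Z(I-Z/3)^{-1}$. Then $|X|,|Y|\le\frac32$ and
\[
Xz\cdot z=\min_b\{Zb\cdot b+3|z-b|^2\},\qquad
Yz'\cdot z'=\max_b\{Zb\cdot b-3|z'-b|^2\}.
\]
Taking $b=(z+z')/2$ in both formulas proves~\eqref{matrix}. The minimizer $b$ in the first formula has $|b|\le\frac32|z|$. After decreasing $c$, we get for $|z|\le c\sigma^{\beta+1}$
\[
U(x+z)\le u(\xi+b)+\tfrac12|p+z-b|^2\le U(x)+p\cdot z+\tfrac12Xz\cdot z+\sigma|b|^2.
\]
The bound for $W$ is symmetric.
\end{proof}

\subsection{Induction on the dimension}

\begin{lemma}[Ordered Paraboloids]\label{lem:pair}
Let $(u,v)$ be a contact pair and $\sigma\in(0,1)$. There are points $x,y\in B_1$ and quadratic polynomials $P,Q$ with $D^2P\le D^2Q+\sigma I$ such that, at scale $c\sigma^{\beta(d)}$, $P$ touches $u$ from above at $x$ and $Q$ touches $v$ from below at $y$.
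\end{lemma}

The inductive step is provided by the next lemma, which is proved in \S\ref{sec:flow}.

\begin{lemma}[Flat Directions]\label{lem:flat}
Let $(u,v)$ be a contact pair in dimension $d\ge1$, and let $1/\sigma$ be a positive integer. There are points $a,b\in B_{3/4}$, a subspace $V$ of dimension $\lfloor d/2\rfloor+1$, and quadratic polynomials $P_1,P_2$ with a common Hessian of norm at most $C$, with the following property. The functions $U=u(a+\cdot)-P_1$ and $W=v(b+\cdot)-P_2$ satisfy
\[
|U(y)|+|W(y)|\le C|y|^2,\qquad U(y+z)\le W(y)+C\sigma(|y|^2+|z|^2)
\]
for all $y\in\R^d$ and $z\in V$ with $|y|,|z|\le c\sigma^5$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:pair}]
The case $d=0$ is trivial. For $d\ge1$ it suffices to obtain $D^2P\le D^2Q+C\sigma I$ when $1/\sigma$ is an integer. Apply Lemma~\ref{lem:flat}. The space $V^\perp$ has dimension $d'=\lceil d/2\rceil-1$, and $\beta(d')=\beta(d)-6$.

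Write points as $(y',t)\in V^\perp\times V$. With $\rho=c\sigma^5\le1/8$ we have
\begin{equation}\label{split}
U(y',t)\le W(y',s)+C_1\sigma(|y'|^2+|t|^2+|s|^2)\quad\text{for }|y'|,|t|,|s|\le\rho.
\end{equation}
Define functions on $V^\perp$ by
\begin{align*}
\overline U(y')&=\max_{|t|\le\rho}\{U(y',t)-(C_1+1)\sigma|t|^2\},\\
\underline W(y')&=\min_{|s|\le\rho}\{W(y',s)+(C_1+1)\sigma|s|^2\}+C_1\sigma|y'|^2.
\end{align*}
Then $\overline U$ and $-\underline W$ are $K$-semiconvex with $K=K(d)$, and $\overline U\le\underline W$ on $B_\rho$. Since $\overline U(0)\ge0\ge\underline W(0)$, they agree at $0$. If $|y'|\le\rho$ and $t$ attains the maximum, then~\eqref{split} with $s=0$ gives
\[
-C|y'|^2\le U(y',0)\le\overline U(y')\le C|y'|^2-\sigma|t|^2.
\]
Hence $|t|\le C\sigma^{-1/2}|y'|$, and the same bound holds for a minimizer $s$. Let $\rho'=c\sigma\rho\le\rho/5$, with $c$ so small that $|t|,|s|\le\rho/2$ whenever $|y'|\le\rho'$.

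The functions $\overline U(\rho'\cdot)/(K\rho'^2)$ and $\underline W(\rho'\cdot)/(K\rho'^2)$ form a contact pair in dimension $d'$. By induction, there are quadratic polynomials $P'$ and $Q'$ with $D^2P'\le D^2Q'+K\sigma I$ which touch $\overline U$ from above and $\underline W$ from below at points of $B_{\rho'}$. The scale of contact is $h=c\rho'\sigma^{\beta(d')}\le\rho/2$, which is a constant times $\sigma^{\beta(d)}$. At the same scale, the polynomials
\[
P'(y')+(C_1+1)\sigma|t|^2\quad\text{and}\quad
Q'(y')-C_1\sigma|y'|^2-(C_1+1)\sigma|t|^2
\]
touch $U$ from above and $W$ from below at the corresponding extremal points. Adding $P_1$ and $P_2$ and translating back completes the induction.
\end{proof}

\subsection{Construction of the flat directions}\label{sec:flow}
The following proof uses convex Hamiltonians supplied by Lemma~\ref{lem:ham} below. We identify a symmetric $2d\times2d$ matrix $Q$ with its quadratic form $Q(y,p)$.

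\begin{proof}[Proof of Lemma~\ref{lem:flat}]
Subtract the common tangent plane from $u$ and $v$, and add $|x|^2$ to both. Then $u-\frac12|x|^2$ is convex, $v-\frac32|x|^2$ is concave, and
\[
\tfrac12|x|^2\le u\le v\le\tfrac32|x|^2\quad\text{on }B_5.
\]
In particular $u$ is $C$-Lipschitz on $B_4$. Set
\[
r=\sigma^5,\qquad T=c_0\sigma,\qquad \delta=\sigma T/n,\qquad N=n/\sigma,
\]
where $c_0\le1/4$ is a small constant and the integer $n$ is so large that $\delta\le r$. Note that $N\delta=T$.

\emph{Step 1: the flow.}
We define convex functions $u_0=u,u_1,\dots,u_N$ on $\R^d$ such that
\begin{equation}\label{close}
|u_j-u|\le CT\quad\text{on }B_3.
\end{equation}
Given $u_j$, let $E_j\subset\R^{2d}$ be the open $3r$-neighborhood of
\[
\Gamma_j=\{(x,p):|x|\le2,\ p\in\partial u_j(x)\}.
\]
By~\eqref{close}, $\Gamma_j\subset B_C$. Since $\partial u_j$ is monotone, Minty's map $(x,p)\mapsto x+p$ does not decrease distances on $\Gamma_j$. An $r$-separated subset of $\Gamma_j$ therefore has at most $Cr^{-d}$ points, and so $|E_j|\le Cr^d$. Let $\Phi_j$ be the function given by Lemma~\ref{lem:ham} for $E_j$, and put
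\begin{equation}\label{flow}
u_{j+1}(x)=\max_p\{p\cdot x-u_j^*(p)+\delta\Phi_j(x,p)\}.
\end{equation}
The maximum is attained because $u_j^*$ is superlinear, and $u_{j+1}$ is convex because $\Phi_j$ is. From $\nabla\Phi_j(0)\cdot(x,p)\le\Phi_j(x,p)\le|x|+|p|$ we get
\[
\min_{|z|\le\delta}u_j(x+z)-\delta|x|\le u_{j+1}(x)\le\max_{|z|\le\delta}u_j(x+z)+\delta|x|.
\]
Iterating back to $u_0$ proves~\eqref{close} for $u_{j+1}$, with $C$ independent of $j$ and $c_0$.

\emph{Step 2: a backward characteristic.}
Let $x_N$ minimize $v+\sigma|x|^2-u_N$ over $\overline B_1$. By~\eqref{close}, we can fix $c_0$ so that $|x_N|<1/2$. Both $u_N$ and $v$ are then differentiable at $x_N$. Let $p_N=\nabla u_N(x_N)$ and
\[
\hat v(y)=v(x_N+y)-v(x_N)-\nabla v(x_N)\cdot y.
\]
We shall construct points $x_j$ at which $u_j$ is differentiable, with gradient $p_j$. We write
\[
w_j(y)=u_j(x_j+y)-u_j(x_j)-p_j\cdot y.
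\]

Given $x_{j+1}$, let $p_j$ attain the maximum in~\eqref{flow} at $x=x_{j+1}$. Let $(q_j,z_j)=\nabla\Phi_j(x_{j+1},p_j)$ and $x_j=x_{j+1}+\delta z_j$. Define
\begin{align*}
\Psi_j(y,p)&=\Phi_j(x_{j+1}+y,p_j+p)-\Phi_j(x_{j+1},p_j)-q_j\cdot y-z_j\cdot p\ge0,\\
g_j(p)&=u_j^*(p_j+p)-u_j^*(p_j)-p\cdot x_j.
\end{align*}
Substitution in~\eqref{flow} gives
\begin{multline}\label{identity}
u_{j+1}(x_{j+1}+y)-u_{j+1}(x_{j+1})-(p_j+\delta q_j)\cdot y\\
=\max_p\{p\cdot y-g_j(p)+\delta\Psi_j(y,p)\}.
\end{multline}
Taking $y=0$ shows that $g_j\ge0$. Hence $p_j\in\partial u_j(x_j)$ and $g_j=w_j^*$. The right side of~\eqref{identity} is thus at least $w_j(y)\ge0$. Since $u_{j+1}$ is differentiable at $x_{j+1}$, it follows that $p_{j+1}=p_j+\delta q_j$. So the left side is $w_{j+1}(y)$, and $0\le w_j\le w_{j+1}$. This also shows that $u_j$ is differentiable at $x_j$. We conclude that $|x_j|<3/4$ for all $j$, and that
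\begin{equation}\label{chain}
\tfrac12|y|^2\le w_0\le w_1\le\dots\le w_N\le\hat v+\sigma|y|^2\le\tfrac52|y|^2\quad\text{on }B_{1/2}.
\end{equation}

The point $(x_{j+1},p_j)$ is within distance $r$ of $\Gamma_j$. By Lemma~\ref{lem:ham} and~\eqref{identity}, there are matrices $0\le Q_j\le(C/r)I$ with $\det Q_j\ge cr^{-d}$ such that
\begin{equation}\label{step}
w_{j+1}(y)\ge p\cdot y-w_j^*(p)+\tfrac\delta2Q_j(y,p)\quad\text{for }|(y,p)|\le r.
\end{equation}

\emph{Step 3: the tangential part of $Q_j$ is small.}
Define symmetric $d\times d$ matrices by the Riccati recursion
\[
M_0=I,\qquad R_jy\cdot y=Q_j(y,M_jy),\qquad M_{j+1}=M_j+\delta R_j.
\]
We claim that $w_j(y)\ge\frac12M_jy\cdot y$ in some neighborhood of $0$. This holds for $j=0$. If it holds for $j$, then $w_j^*(p)\le\frac12M_j^{-1}p\cdot p$ for small $p$, because $w_j$ is convex and $M_j\ge I$. Taking $p=M_jy$ in~\eqref{step} proves the claim for $j+1$.

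By~\eqref{chain}, $M_N\le5I$, and so $\sum_j\delta\tr R_j\le4d$. Divide $\{0,\dots,N-1\}$ into $1/\sigma$ blocks of $n$ consecutive indices. One block $J=\{i,\dots,i+n-1\}$ satisfies, with $M=M_i$,
\begin{equation}\label{block}
\sum_{j\in J}\delta\tr R_j\le4d\sigma,\qquad |M_j-M|\le4d\sigma\quad(j\in J).
\end{equation}
Since $n\delta=c_0\sigma^2$, at least half of the indices in $J$ satisfy $\tr R_j\le8d/(c_0\sigma)$. We call these indices good.

\emph{Step 4: the transverse part of $Q_j$ is large.}
Define $A_j$ by $A_jp\cdot p=Q_j(0,p)$. The form $(y,p)\mapsto Q_j(y,M_jy+p)$ has the same determinant as $Q_j$, and its diagonal blocks are $R_j$ and $A_j$. Fischer's inequality gives $\det R_j\det A_j\ge\det Q_j$. For good $j$ we thus have
\[
\det(rA_j)\ge c\sigma^d,\qquad rA_j\le CI.
\]
Let $\nu=\lfloor d/2\rfloor+1$ and let $\lambda$ be the $\nu$-th largest eigenvalue of $A_j$. Then $(r\lambda)^{d-\nu+1}\ge c\sigma^d$. Since $d-\nu+1\ge d/2$, we get $\lambda\ge c\sigma^2/r=c\sigma^{-3}$. Hence $A_j\ge c\sigma^{-3}\Pi_j$ for an orthogonal projection $\Pi_j$ of rank $\nu$. Set $\Pi_j=0$ for the other $j\in J$.

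Since $Q_j\ge0$, we have $Q_j(y,p)\ge\frac12Q_j(0,p-M_jy)-Q_j(y,M_jy)$. Together with~\eqref{block}, this gives
\[
Q_j(y,p)\ge c\sigma^{-3}|\Pi_j(p-My)|^2-(C/\sigma+\tr R_j)|y|^2.
\]
Therefore there are numbers $e_j\ge0$ such that, for $j\in J$,
\begin{equation}\label{gain}
\tfrac\delta2Q_j(y,p)\ge\frac{c_1}{n\sigma}|\Pi_j(p-My)|^2-e_j|y|^2,\qquad\sum_{j\in J}e_j\le C\sigma.
\end{equation}

The average of $\Pi_j$ over the good indices has trace $\nu$ and eigenvalues in $[0,1]$. Its $\nu$-th largest eigenvalue is therefore at least $1/d$. So $\overline\Pi=\frac1n\sum_{j\in J}\Pi_j$ has $\nu$ orthogonal eigenvectors with eigenvalues at least $1/(2d)$. Let $V$ be their span.

\emph{Step 5: translation along $V$.}
Let $z\in V$ and $|y|,|z|\le cr$. Choose $\xi$ with $\overline\Pi\xi=z$ and $|\xi|\le2d|z|$. Define
\[
y_i=y+z,\qquad y_{j+1}=y_j-\Pi_j\xi/n\quad(j\in J).
\]
Then $y_{i+n}=y$ and $|y_j|\le C(|y|+|z|)$. For $j\in J$ take any $p\in\partial w_j(y_j)$. By~\eqref{chain}, $|p|\le10|y_j|$, so~\eqref{step} applies at $(y_{j+1},p)$ if $c$ is small. It reads
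\[
w_{j+1}(y_{j+1})-w_j(y_j)\ge p\cdot(y_{j+1}-y_j)+\tfrac\delta2Q_j(y_{j+1},p).
\]
The convex function $P(y)=\frac12My\cdot y$ satisfies $P(y_{j+1})-P(y_j)\le My_{j+1}\cdot(y_{j+1}-y_j)$. Write $\pi=\Pi_j(p-My_{j+1})$. Subtracting and using~\eqref{gain}, we find
\begin{align*}
(w_{j+1}-P)(y_{j+1})-(w_j-P)(y_j)
&\ge-\frac{\pi\cdot\xi}{n}+\frac{c_1|\pi|^2}{n\sigma}-e_j|y_{j+1}|^2\\
&\ge-\frac{\sigma|\xi|^2}{4c_1n}-e_j|y_{j+1}|^2.
\end{align*}
Summing over $J$ and using~\eqref{chain} gives
\[
(w_0-P)(y+z)\le(\hat v-P)(y)+C\sigma(|y|^2+|z|^2).
\]
The lemma follows with $a=x_0$, $b=x_N$, $U=w_0-P$ and $W=\hat v-P$. The bounds on $|U|$ and $|W|$ come from~\eqref{chain} and $I\le M\le5I$.
\end{proof}

\begin{lemma}[Convex Hamiltonians]\label{lem:ham}
Let $E\subset\R^{2d}$ be a nonempty bounded open set and $r>0$. There is a smooth, convex, $1$-Lipschitz function $\Phi$ on $\R^{2d}$ with $\Phi(0)=0$ and the following property. For every ball $B_r(Z)\subset E$ there is a matrix $Q\ge0$ such that
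\[
Q\le D^2\Phi\le(C/r)I\ \text{ on }B_r(Z),\qquad\det Q\ge c/|E|.
\]
\end{lemma}

\begin{proof}
By Brenier's theorem~\cite{Bre}, there is a convex function $\Phi_0$ whose gradient pushes normalized Lebesgue measure on $E$ forward to normalized Lebesgue measure on $B_1$. By McCann's change of variables theorem~\cite[Theorem~4.4]{McC}, the density $H$ of the absolutely continuous part of $D^2\Phi_0$ satisfies $\det H=|B_1|/|E|$ almost everywhere in $E$. Replace $\Phi_0$ by the supremum of its affine minorants with slopes in $\overline B_1$. This leaves it unchanged on $E$ and makes it $1$-Lipschitz on $\R^{2d}$.

Fix a smooth, compactly supported probability density $\eta$ which is positive on $\overline B_2$, and let $\eta_r=r^{-2d}\eta(\cdot/r)$. Let $\Phi$ be $\Phi_0*\eta_r$ minus its value at $0$. Then $D^2\Phi\le(C/r)I$. The singular part of $D^2\Phi_0$ is nonnegative, so on $B_r(Z)$
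\[
D^2\Phi\ge H*\eta_r\ge Q:=\frac{c}{|B_r|}\int_{B_r(Z)}H.
\]
The function $\det^{1/(2d)}$ is concave on nonnegative matrices. Jensen's inequality gives the bound on $\det Q$.
\end{proof}

\section{Sharpness of the Exponent}

\subsection{An equation with slow convergence}
We write
\[
\Delta_iw(x)=\frac{w(x+he_i)-2w(x)+w(x-he_i)}{h^2}.
\]
Let $G(x,M)$ be Lipschitz on $\R^d\times\R^d$ and nondecreasing in each $M_i$, with $G(\cdot,0)$ bounded. Consider the equation and the scheme
\begin{equation}\label{example}
\begin{aligned}
w&=G(x,\partial_1^2w,\dots,\partial_d^2w)&&\text{in }\R^d,\\
w^h&=G(x,\Delta_1w^h,\dots,\Delta_dw^h)&&\text{on }h\Z^d.
\end{aligned}
\end{equation}
The equation has a unique bounded viscosity solution, by comparison and Perron's method~\cite{CIL}. Comparison with translates shows that it is Lipschitz. The scheme has a unique bounded solution by the contraction principle, and $|w^h|\le\sup|G(\cdot,0)|$. Thus Theorem~\ref{thm:rate} applies with $\e=h$, $m=0$, $\gamma=\ell=1$ and $k=3$. It gives $\sup|w^h-w|\le Ch^{c/\log(d+1)}$ with an absolute constant $c$.

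\begin{theorem}[Slow Convergence]\label{thm:sharp}
Let $n\ge1$ and $d>7^n$. There is a function $G$ as above such that
\[
\limsup_{h\to0}\ h^{-72/(n+60)}\sup_{h\Z^d}|w^h-w|>0.
\]
Consequently, the best exponent valid for all problems~\eqref{example} in dimension $d\ge8$ lies between $c/\log d$ and $C/\log d$, with absolute constants $c,C>0$.
\end{theorem}

A large error is easy to produce if $G$ may oscillate in $x$ on the scale of the grid. We start from such an example and add variables, so that position on fine scales can be read from second derivatives. Each round makes the required dependence on $x$ coarser by a factor $\Lambda$ and multiplies the dimension by at most $7$.

From now on $\Lambda$ is a large integer and $\sigma=\Lambda^{-24}$.

\begin{definition}[Model]
Let $K\ge1$. Let $r_1,\dots,r_d$ be \emph{scales} such that each $r_i/h$ is an integer power of $\Lambda$ and at least $1/\sigma$. A \emph{model} with constant $K$ consists of $u\in C^2(\R^d)$ and $v:h\Z^d\to\R\cup\{+\infty\}$, $v\not\equiv+\infty$, with the following properties.
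\begin{itemize}
\item[(M1)] We have $|\partial_iu|\le Kr_i$ and $|\partial_i^2u|\le K/\sigma$. Both $|u|$ and the finite values of $|v|$ are at most $K\max_ir_i^2$.
\item[(M2)] If $v(\tilde x)<\infty$ and $|x_j-\tilde x_j|\le\sigma r_j/K$ for all $j$, then for some $i$
\[
\Delta_iv(\tilde x)\le\partial_i^2u(x)-\sigma/K.
\]
\end{itemize}
\end{definition}

The rescaling $(u,v)\mapsto\lambda^2(u,v)(\cdot/\lambda)$ multiplies $h$ and all scales by $\lambda$ and preserves $K$.

\begin{lemma}[Coarsening]\label{lem:coarse}
For every $K$ there are $K'$ and $\Lambda_0$ such that the following holds for $\Lambda\ge\Lambda_0$. From a model with constant $K$ in dimension $d$, one can construct a model with constant $K'$ in dimension $d+6$, with the same $h$. The scale $r_1$ is replaced by seven scales in $[\Lambda r_1,\Lambda^{13}r_1]$, and the other scales are unchanged.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
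Let $h=\Lambda^{-n-60}$ and $r_0=h/\sigma$. The functions $u(x)=-\sigma h^2\cos(2\pi x/h)$ and $v=0$ form a one-dimensional model with scale $r_0$ and constant $40$. For $j=1,\dots,n$ in turn, apply Lemma~\ref{lem:coarse} to every variable of scale $\Lambda^{j-1}r_0$. We obtain a model in at most $D=7^n$ variables whose constant $K$ depends only on $n$. Its scales lie in
\[
[\Lambda^nr_0,\Lambda^{n+12}r_0]\subset[\sigma^2,\sigma].
\]
Adding variables on which nothing depends, we regard it as a model in $\R^D$. Define
\[
G_\Lambda(x,M)=\sup_{x'\in\R^D}\Bigl[\min\bigl\{0,\ \min_i(M_i-\sigma^2\partial_i^2u(x'))\bigr\}-|x-x'|\Bigr].
\]
This function is nondecreasing in $M$. It is $1$-Lipschitz in $x$, and $1$-Lipschitz in $M$ for the maximum norm. For large $\Lambda$ it is within $K\sigma\le1$ of $\min\{0,M_1,\dots,M_D\}$. Let $w$ and $w^h$ solve~\eqref{example} for $G_\Lambda$.

Taking $x'=x$ and using $|u|\le K\sigma^2$, we see that $\sigma^2u-K\sigma^4$ is a subsolution. Hence $w\ge-2K\sigma^4$.

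Next, if $v(\tilde x)<\infty$ and $M_i\le\sigma^2\Delta_iv(\tilde x)$ for all $i$, then $G_\Lambda(\tilde x,M)\le-\sigma^3/K$. Indeed, (M2) bounds the bracket when $|x'-\tilde x|\le\sigma^3/K$, and its last term does so otherwise. Let $\eta>0$ and choose $\tilde x$ at which $w^h-\sigma^2v$ is within $\eta$ of its supremum. Then $\Delta_iw^h(\tilde x)\le\sigma^2\Delta_iv(\tilde x)+2\eta/h^2$, so the scheme gives $w^h(\tilde x)\le-\sigma^3/K+2\eta/h^2$. Letting $\eta\to0$, we find for all $\Lambda\ge\Lambda_1(n)$ that
\[
\sup|w^h-w|\ge\frac{\sigma^3}{2K}=\frac{h^{72/(n+60)}}{2K}.
\]

To obtain a single equation, we use $x_d$ as a parameter. When $x_d$ is an integer $\Lambda\ge\Lambda_1$, let $G=G_\Lambda$, acting on the first $D$ components of $x$ and $M$. Interpolate linearly in $x_d$, and let $G=G_{\Lambda_1}$ for $x_d\le\Lambda_1$. Then $G$ is Lipschitz. Both problems in~\eqref{example} are solved slice by slice, and the slice $x_d=\Lambda$ is a lattice hyperplane for $h=\Lambda^{-n-60}$. The last estimate therefore holds along this sequence of mesh sizes.
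\end{proof}

\subsection{Coarsening one variable}

\begin{proof}[Proof of Lemma~\ref{lem:coarse}]
Rescale so that $r_1=1$. Then $h\le\sigma$, and $1/h$ is a power of $\Lambda$. In this proof $C$ denotes absolute constants. We set
\[
A=C_0K,\qquad\delta=\frac{\sigma}{C_1AK},\qquad N=\Lambda^{11},
\]
where $C_0$ and then $C_1$ are large absolute constants. We take $\Lambda$ large depending on $K$.

Write the old variables as $(\xi_1,x')$. The new variables are $\xi_2,\xi_3,\tau,s,y_+,y_-$, and $\xi=(\xi_1,\xi_2,\xi_3)$. We assign the scale $\Lambda$ to $\xi_1,\xi_2,\xi_3,\tau$, the scale $\Lambda^2$ to $s$, and the scale $\Lambda^{13}$ to $y_\pm$. Each of $y_\pm$ will store a cubic polynomial in $\xi$, and $s,\tau$ will select one of the two.

\emph{Step 1: the function $u'$.}
A \emph{mode} is a triple $\mu=(o,a,b)$ with
\[
o\in\{0,\dots,7\}^3,\qquad a\in\Lambda^{-2}\Z,\ |a|\le2\Lambda^2,\qquad b\in\Lambda^{-1}\Z^3,\ |b|\le2\Lambda.
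\]
There are at most $N$ modes. Fix an $N$-periodic map $j\mapsto\mu(j)$ from $\Z$ onto the set of modes. For a given mode, let $\eta\in[-4,4)^3$ be the representative of $\xi-o$ modulo $8\Z^3$. Fix $\zeta\in C_c^\infty(B_4)$ equal to $1$ on $B_3$, and set
\[
f_\mu(\xi)=a+\zeta(\eta)\bigl(b\cdot\eta+\eta_1(\eta_2^2-\eta_3^2)\bigr),\qquad
g_\mu(\xi,x')=u(\xi_1-\delta b_1,x')+f_\mu(\xi).
\]

Fix a smooth function $\vartheta\ge0$, supported in $[-\frac34,\frac34]$, with $\sum_j\vartheta(\cdot-j)=1$. Thus $\vartheta=1$ on $[-\frac14,\frac14]$. Let
\[
\chi=\sum_j(-1)^j\vartheta(\cdot-j),\qquad\omega_\pm=\tfrac12\bigl(1\pm\chi(s)\chi(\tau/\Lambda)\bigr),
\]
and define the convex combinations
\[
u'=\sum_{\pm}\sum_j\omega_\pm\,\vartheta(Ny_\pm-j)\,g_{\mu(j)},\qquad
f=\sum_{\pm}\sum_j\omega_\pm\,\vartheta(Ny_\pm-j)\,f_{\mu(j)}.
\]
We have $|g_\mu-u(\xi_1,x')|\le C\Lambda^2$ and $|\nabla f_\mu|+|D^2f_\mu|\le C\Lambda$. So the first derivatives of $u'$ are bounded by $K+C\Lambda$ in $\xi$ and $\tau$, by $C\Lambda^2$ in $s$, and by $C\Lambda^{13}$ in $y_\pm$. Those in $x'$ obey the old bounds. The pure second derivatives are bounded by $K/\sigma+CN^2\Lambda^2=(K+C)/\sigma$. Thus $u'$ satisfies (M1).

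\emph{Step 2: changing the mode.}
For $|\eta|\le3$ define
\[
E_\mu=\tfrac12|\nabla f_\mu|^2+\tfrac12\Lambda^{-2}f_\mu^2,\qquad\psi_\mu=E_\mu+A|\eta|^2.
\]
There the pure second derivatives of $f_\mu$ are $0$, $2\eta_1$ and $-2\eta_1$. Differentiation gives
\begin{equation}\label{psi}
|\partial_1^2\psi_\mu|+|\partial_2^2\psi_\mu-2b_1|+|\partial_3^2\psi_\mu+2b_1|\le CA.
\end{equation}

For each $\mu$ and $\xi$ with $1\le|\eta|\le2$, we choose a new mode $\mu'=(o',a',b')$ and numbers $l,H$. First choose $o'$ so that the corresponding $\eta'$ has $|\eta'|^2\le3/4$. There are two cases.
\begin{itemize}
\item \emph{Fast change}, when $E_\mu(\xi)\le\Lambda^2$. Choose $b'$ and then $a'$ so that
\begin{equation}\label{match}
|\nabla(f_\mu-f_{\mu'})(\xi)|\le\Lambda^{-1},\qquad|(f_\mu-f_{\mu'})(\xi)|\le\Lambda^{-2}.
\end{equation}
This gives a mode, since $|b'|\le\sqrt2\Lambda+C$ and $|a'|\le\sqrt2\Lambda^2+C\Lambda$. Also $|b-b'|\le C$ and $E_{\mu'}(\xi)\le E_\mu(\xi)+C$. Set $l=1$ and $H=A/8$.
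\item \emph{Slow change}, when $E_\mu(\xi)>\Lambda^2$. Take $a'=0$ and $b'=0$, so that $E_{\mu'}(\xi)\le C$. Set $l=\Lambda$ and $H=\Lambda^2/2$.
\end{itemize}
Since $|\eta|^2-|\eta'|^2\ge1/4$ and $A$ is large, in both cases
\begin{equation}\label{drop}
\psi_{\mu'}(\xi)+H+1\le\psi_\mu(\xi).
\end{equation}

\emph{Step 3: the function $v'$.}
We work on the lattice $h\Z^7$ in the variables $(\xi,\tau,s,y_\pm)$. When $s\in\Z$ and $\tau\in\Lambda\Z$, one of $\omega_\pm$ is $1$ and the other is $0$. We call the corresponding variables $y_\pm$ \emph{selected} and \emph{idle}. Such a point is a \emph{rest point of mode $\mu$} if the selected variable equals $j/N$ with $\mu(j)=\mu$. We assign values to lattice points by three rules.
\begin{itemize}
\item[(a)] A rest point of mode $\mu$ with $|\eta|\le2$ receives the value $\psi_\mu(\xi)$.
\item[(b)] For each such point with $|\eta|\ge1$, take $\mu',l,H$ from Step~2 and fix $j'$ with $\mu(j')=\mu'$. On the line through the point in the direction of the idle variable $y$, assign
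\[
\psi_{\mu'}(\xi)+H+\tfrac12t(1-t),
\]
where $t\in[0,1)$ is the fractional part of $y-j'/N$.
\item[(c)] From each point of that line with $t=0$, move by $\lambda\in[-l,l]\cap h\Z$, in the direction $s$ for a fast change and $\tau$ for a slow change. Assign
\[
\psi_{\mu'}(\xi)+H(1-\lambda^2/l^2).
\]
\end{itemize}
Each point receives finitely many values. Let $\Psi$ be the least of them, or $+\infty$ if there are none. Set
\[
v'=v(\xi_1,x')+f+\delta\Psi.
\]
Then $v'\not\equiv+\infty$, and $v'$ satisfies (M1).

Call a value \emph{interior} if it comes from (a) with $|\eta|<1$, from (b) with $t\ne0$, or from (c) with $|\lambda|<l$. Wherever $\Psi$ is finite, it equals an interior value. Indeed, by~\eqref{drop}, a value (a) with $|\eta|\ge1$ exceeds a value (b) at the same point. A value (b) with $t=0$ equals the value (c) with $\lambda=0$. Finally, when $|\lambda|=l$ in (c), the selected and idle variables have been exchanged, and the value equals the interior value (a) for $\mu'$.

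If $\Psi$ equals an interior value at a point, the same formula bounds $\Psi$ from above at the neighboring points: in the directions $\xi_i$ for (a), and along the line or segment for (b) and (c). In these directions, the second differences of $\Psi$ are at most those of the formula.

\emph{Step 4: verification of \textup{(M2)}.}
Let $c_2<1/4$ be a small absolute constant. Choose $K'\ge\sigma/(c_2\delta)$, depending only on $K$, large enough for (M1). Let $\tilde z$ be a lattice point with $v'(\tilde z)<\infty$, and mark its coordinates with tildes. Let $z$ be as in (M2) for the new scales and $K'$. Then
\[
|\xi_i-\tilde\xi_i|,\ |\tau-\tilde\tau|\le c_2\delta\Lambda,\qquad
|s-\tilde s|\le c_2\delta\Lambda^2,\qquad N|y_\pm-\tilde y_\pm|\le c_2.
\]
Hence, if one of $s$, $\tau/\Lambda$, $Ny_\pm$ is an integer at $\tilde z$, the cutoffs in that variable are constant near $z$ and have the same values as at $\tilde z$. It suffices to find a direction in which
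\begin{equation}\label{goal}
\Delta_iv'(\tilde z)-\partial_i^2u'(z)\le-\delta/2.
\end{equation}
We distinguish cases according to the interior value at $\tilde z$.

\emph{Rule \textup{(a)}.} Near $z$ we have $u'=g_\mu$, and near $\tilde z$ we have $f=f_\mu$. Let $\varrho=\xi_1-\delta b_1-\tilde\xi_1$. By~\eqref{psi}, the left side of~\eqref{goal} is at most $-2\varrho+CA\delta$ in the direction $\xi_2$, and at most $2\varrho+CA\delta$ in the direction $\xi_3$. So either~\eqref{goal} holds, or $|\varrho|\le CA\delta\le\sigma/K$. In the latter case, apply (M2) for $(u,v)$ to the points $(\xi_1-\delta b_1,x')$ and $(\tilde\xi_1,\tilde x')$. In the direction it provides, the terms $f_\mu$ and $\delta\Psi$ contribute at most $CA\delta$. The left side of~\eqref{goal} is then at most $-\sigma/K+CA\delta\le-\delta$.

\emph{Rule \textup{(b)}.} The idle variable has weight zero at both points, so $u'$ and $f$ do not depend on it there. In its direction, the left side of~\eqref{goal} is at most $-\delta$.

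\emph{Rule \textup{(c)}.} We use the direction of the segment. Let $\phi=f_\mu-f_{\mu'}$, and let $\rho$ denote $s$ for a fast change and $\tau/\Lambda$ for a slow change. Up to terms independent of $\rho$, we have $u'=\pm\frac12\chi(\rho)(g_\mu-g_{\mu'})$ and $f=\pm\frac12\chi(\rho)\phi$, with the same sign. Also $|g_\mu-g_{\mu'}-\phi|\le K\delta|b-b'|$ by (M1). The left side of~\eqref{goal} is therefore at most
\[
\frac{C}{l^2}\Bigl(K\delta|b-b'|+|\phi(\xi)-\phi(\tilde\xi)|+|\phi(\tilde\xi)|\bigl(|\rho-\tilde\rho|+h^2\bigr)\Bigr)-\frac{2H\delta}{l^2}.
\]

For a fast change, \eqref{match} holds at $\tilde\xi$, and $|D^2\phi|\le C$ between $\xi$ and $\tilde\xi$. Since $\delta\Lambda^2\le1$, the bound is at most $CK\delta-A\delta/4\le-\delta$.

For a slow change, $|b-b'|+|\nabla\phi|\le C\Lambda$, $|\phi|\le C\Lambda^2$ and $|\rho-\tilde\rho|\le c_2\delta$. The bound is at most $C(K\delta/\Lambda+c_2\delta+h^2)-\delta$. This is at most $-\delta/2$ when $c_2$ is small and $\Lambda$ is large.
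\end{proof}

\section{Applications}

\subsection{Isaacs equations}
Consider
\[
F(x,r,p,X)=\inf_i\sup_j\bigl\{-\tr(\Sigma_{ij}\Sigma_{ij}^TX)-b_{ij}\cdot p+c_{ij}r-f_{ij}\bigr\},
\]
where the index sets are arbitrary and the coefficients are uniformly bounded and uniformly Lipschitz in $x$. The matrices $\Sigma_{ij}$ may be singular. If $c_{ij}\ge\lambda>0$, then $F$ is admissible with $\psi=1$ and $\ell=1$; for (F2), see~\cite[Example~3.6]{CIL}. On $\R^d$ the bounded solution is H\"older continuous~\cite{JK}. Theorem~\ref{thm:rate} then gives the error bound $C(\e^\kappa+m(\e))$ for every stable solution of a consistent, nearly monotone scheme. Since degeneracy is allowed, one of the variables may be time.

Suppose instead that $c_{ij}\ge0$, that the equation is uniformly elliptic, and that $\Omega$ is bounded. Then (F3) holds with $\psi=C-e^{\lambda x_1}$ near $\overline\Omega$, for large $\lambda$ and $C$. For a Lipschitz solution, the exponent in~\eqref{rate} is thus independent of the ellipticity constants.

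\subsection{Filtered schemes for the Monge--Amp\`ere equation}
Let $d\ge2$. For $a\in\R^d$ and $0\le\delta\le1$, write
\[
\mathcal M_\delta(a)=\prod_i\max(a_i,\delta)+\sum_i\min(a_i,\delta).
\]
The monotone scheme of~\cite{FO} on a finite grid is
\[
F_M[w]=f-\min_{(\nu_1,\dots,\nu_d)}\mathcal M_\delta(\mathcal D_{\nu_1\nu_1}w,\dots,\mathcal D_{\nu_d\nu_d}w).
\]
At each interior grid point, the minimum is over a family of orthonormal bases which approximates every orthonormal basis to within $d\theta$. The operator $\mathcal D_{\nu\nu}$ is the three-point second difference in the direction $\nu$. Its arms have length at most $\rho$, and may be unequal near the boundary. The filtered scheme is
\[
F_M+m\,S\bigl((F_A-F_M)/m\bigr)=0,
\]
where $0<m\le1$, the filter satisfies $|S|\le1$, and $F_A$ is any scheme.

\begin{corollary}
Let $\Omega$ be bounded and convex. Suppose that, for some fixed $R$, each boundary point lies on the boundary of a ball of radius $R$ containing $\Omega$. Let $f\ge0$ and $g$ be H\"older continuous with exponent $\gamma_0$. Let $u\in C(\overline\Omega)$ be the convex viscosity solution of $\det D^2u=f$ with boundary values $g$. Then every solution $u^\e$ of the filtered scheme with boundary values $g$ satisfies
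\[
\max_\G|u^\e-u|\le C\bigl((\rho+d\theta+\delta)^\kappa+m^{1/d}\bigr),\qquad\kappa=\kappa(d,\gamma_0)>0.
\]
\end{corollary}

\begin{proof}
Let $F(x,X)=f(x)-\min\mathcal M_0(X\nu_1\cdot\nu_1,\dots,X\nu_d\cdot\nu_d)$, with the minimum over all orthonormal bases. The minimum equals $\det X$ if $X\ge0$ and is negative otherwise, so $u$ solves $F[u]=0$. Condition (F1) is clear, and (F2) holds because~\eqref{matrix} implies $X\le Y$.

For $t\le1$, adding $t$ to every $a_i$ increases $\mathcal M_0(a)$ by at least $(t/2)^d$. The increase comes from the sum if some $a_i\le-t/2$, and from the product otherwise. Thus (F3) holds with $\ell=d$ and $\psi=C-\frac12|x|^2$, cut off away from $\overline\Omega$. Taylor's theorem gives consistency with $\e=\rho+d\theta+\delta$.

At an interior maximum of $u^\e+|x|^2$ we would have $F_M[u^\e]>1$. For large $C$, at an interior minimum of $u^\e-C|x|^2$ we would have $F_M[u^\e]<-1$. Both are impossible, so $u^\e$ is stable.

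Let $x_0\in\partial\Omega\cap\partial B_R(z)$ with $\Omega\subset B_R(z)$. The affine function $l(x)=(x_0-z)\cdot(x_0-x)$ is at least $\frac12|x-x_0|^2$ on $\overline\Omega$. After a cutoff, barriers are given by
\begin{align*}
\phi^+&=g(x_0)+s/2+Cs^{-2/\gamma_0}l,\\
\phi^-&=g(x_0)-s/2-Cs^{-2/\gamma_0}l+C(|x-z|^2-R^2).
\end{align*}
Comparing $u$ with $\phi^\pm$ and optimizing in $s$ gives $|u(x)-u(x_0)|\le C|x-x_0|^\gamma$ for some $\gamma=\gamma(\gamma_0)\in(0,\gamma_0]$. Given $x,y\in\Omega$, let $x_0$ be the point where the ray from $x$ through $y$ meets $\partial\Omega$. By convexity,
\[
u(y)-u(x)\le\frac{|y-x|}{|x_0-x|}\bigl(u(x_0)-u(x)\bigr)\le C|y-x|^\gamma.
\]
Theorem~\ref{thm:rate} now applies, with $k$ depending on $d$ and $\gamma_0$.
\end{proof}

\section{Conclusions}
Under H\"older versions of the standard assumptions, nearly monotone schemes converge at an algebraic rate, with no need for convexity or uniform ellipticity. The proof is the usual comparison argument, with the theorem on sums replaced by a version that holds at a finite scale.

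The best general exponent has order $1/\log d$, so the dimension-free rates of the convex theory do not extend to nonconvex equations. The exponent we prove is small, and the example of Theorem~\ref{thm:sharp} is informative only in very high dimension. The optimal exponents in dimensions two and three remain open. Our estimate is also a worst-case bound, and does not address the higher order observed for filtered schemes on smooth solutions.

\end{document}
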